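\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title[Supercritical bubbling in noncontractible domains]{Supercritical bubbling solutions in every noncontractible domain}
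\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet problem
\[
A^s_\Omega u=u^{\frac{n+2s}{n-2s}+\ep},\quad u>0\quad\text{in }\Omega,
\]
where $A^s_\Omega$ is the spectral fractional Laplacian, the restricted fractional Laplacian, or the classical Laplacian. We prove that it is solvable for all small $\ep>0$ whenever the smooth bounded domain $\Omega$ is not contractible. More precisely, for every large integer $m$ there are solutions that blow up at exactly $m$ points as $\ep\to0$, so the number of solutions tends to infinity. No symmetry, no smallness of the holes and no condition on the Green function is assumed. The result is new also for the classical Laplacian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are concerned with the slightly supercritical problem
\begin{equation}\label{P}
A^s_\Omega u=u^{p},\quad u>0\quad\text{in }\Omega,\qquad p=p^*+\ep,\quad p^*=\frac{n+2s}{n-2s},
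\end{equation}
under homogeneous Dirichlet conditions. Here $\Omega\subset\R^n$, $n\ge2$, is a smooth bounded connected open set, $0<s\le1$, $n>2s$, and $\ep>0$ is small.

For $s=1$, Pohozaev's identity excludes solutions in star-shaped domains. Bahri and Coron \cite{BC} proved that the critical problem $\ep=0$ has a solution if $\Omega$ has nontrivial reduced homology with $\mathbb Z_2$ coefficients. Passaseo \cite{Pa} showed that such a hypothesis is not sufficient when $n\ge4$ and $p\ge(n+1)/(n-3)$. This leaves the question of whether topology alone produces solutions for $p$ slightly above $p^*$.

The known answers need more than topology. Del Pino, Felmer and Musso found two-bubble solutions under a sign condition on the Green function, which holds in domains with a small hole \cite{dPFM2}. They found solutions with more bubbles in domains with several small holes \cite{dPFM1} or with rotational symmetry \cite{dPFM3}. Khenissy and Rey \cite{KR} gave a two-bubble criterion in terms of the level sets of the function $\varphi$ in \eqref{phi} below, and Pistoia and Rey \cite{PR} obtained several solutions in pierced domains. Molle and Passaseo constructed solutions with many peaks in symmetric domains \cite{MP1} and in perturbed domains \cite{MP2}.

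For $s<1$, bubbling in the slightly subcritical case was studied by Choi, Kim and Lee \cite{CKL}. The work closest to ours is that of D\'avila, L\'opez R\'ios and Sire \cite{DLS}. They reduce \eqref{P} to finding stable critical sets of the function $\Psi_m$ in \eqref{Psi}, and they find such sets for $m=2$ under the hypotheses of \cite{dPFM2}. We show here that stable critical sets exist in every noncontractible domain, for every large $m$. The operator $A^s_\Omega$ may be either of the following.

\subsubsection*{The spectral Laplacian} This is the power $s\in(0,1]$ of the Dirichlet Laplacian of $\Omega$, with $u=0$ on $\partial\Omega$. It includes $-\Delta$.

\subsubsection*{The restricted fractional Laplacian} This is the Fourier multiplier $(-\Delta)^s$, $s\in(0,1)$, acting on functions that vanish on $\R^n\setminus\Omega$.

\medskip
Put $N=n-2s$. Let $\varGamma(x,y)=a_{n,s}|x-y|^{-N}$ be the fundamental solution, $G$ the Green function of $A^s_\Omega$ (extended by zero), $H=\varGamma-G$ its regular part, and $R(x)=H(x,x)$ the Robin function. A solution of \eqref{P} is a function $u\in C(\overline\Omega)$, positive in $\Omega$, with $u=\int_\Omega G(\cdot,y)u(y)^p\di y$. The bubbles are
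\[
w_{\lambda,\xi}(x)=\lambda^{-N/2}w\Big(\frac{x-\xi}{\lambda}\Big),\qquad w(x)=b_{n,s}(1+|x|^2)^{-N/2},
\]
normalized by $(-\Delta)^sw=w^{p^*}$. We set
\[
\alpha=\int_{\R^n}w^{p^*},\qquad \omega=\frac1{p^*+1}\int_{\R^n}w^{p^*+1},\qquad \beta=\frac{\omega}{\alpha^2}.
\]
Let $F_m(Y)$ be the set of $m$-tuples of distinct points of $Y$. On $\D_m=F_m(\Omega)\times(0,\infty)^m$ define
\begin{equation}\label{Psi}
\begin{gathered}
Q(\xi,\Lambda)=\sum_{i\ne j}G(\xi_i,\xi_j)\Lambda_i\Lambda_j-\sum_iR(\xi_i)\Lambda_i^2,\\
\Psi_m(\xi,\Lambda)=-\tfrac12Q(\xi,\Lambda)+\sum_i\log\Lambda_i .
\end{gathered}
\end{equation}
We use the following form of a notion due to Li \cite{Li}.

\begin{definition}[Stable critical set]
A compact set $\A$ of critical points of $\Psi_m$ is \emph{stable} if, for every open set $O$ with $\A\subset O\Subset\D_m$, every function close enough to $\Psi_m$ in $C^1(O)$ has a critical point in $O$.
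\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Assume that $\Omega$ is not contractible. There is an integer $\kappa\geq1$, depending only on $\Omega$ and the operator, such that the following holds for all integers $m>2\kappa(1+1/N)$ with at most $\kappa$ exceptions, and hence for all large $m$.

The function $\Psi_m$ has a stable critical set $\A$. There is $\ep_m>0$ such that, for $0<\ep<\ep_m$, problem \eqref{P} has a solution $u_\ep$ satisfying
\begin{equation}\label{profile}
u_\ep=(1+o(1))\sum_{i=1}^m w_{\mu_{i\ep},\xi_{i\ep}}+O(\ep^{1/2}),\qquad \mu_{i\ep}=(\beta\ep\Lambda_{i\ep}^2)^{1/N},
\end{equation}
uniformly in $\Omega$, where $\dist((\xi_\ep,\Lambda_\ep),\A)\to0$ as $\ep\to0$.
\end{theorem}

The number $\kappa$ is defined in \eqref{kappa}.

\begin{corollary}\label{cor}
If $\Omega$ is not contractible, then for every $k\ge 1$ problem \eqref{P} has at least $k$ solutions for all sufficiently small $\ep>0$.
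\end{corollary}

For $s=1$, the examples quoted above show that neither the noncontractibility of $\Omega$ nor the smallness of $\ep$ can be omitted. Our topological hypothesis is weaker than that of \cite{BC}, since it admits acyclic domains with nontrivial fundamental group. We make no claim about $\ep=0$ in such domains, and we do not estimate $\ep_m$.

\subsubsection*{Two-bubble solutions} The critical points of $\Psi_2$ correspond to the critical points at negative levels of
\begin{equation}\label{phi}
\varphi(x,y)=R(x)^{1/2}R(y)^{1/2}-G(x,y),
\end{equation}
which we set equal to $-\infty$ on the diagonal. The two-bubble theorems of \cite{dPFM2,DLS} require a compact manifold $\M\subset\Omega$ such that $\varphi<0$ on $\M\times\M$, the restriction $H^k(\Omega)\to H^k(\M)$ is nonzero for some $k\ge1$, and either $k$ is odd or $H^{2k}(\Omega)=0$. For existence, the last condition can be dropped and the first can be weakened.

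\begin{theorem}\label{two}
Suppose that there are a compact set $\M\subset\Omega$, a point $x_0\in\Omega$ and $k\ge1$ such that $\varphi(x_0,\cdot)<0$ on $\M$ and $H^k(\Omega;\mathbb Z)\to H^k(\M;\mathbb Z)$ is nonzero. Then the conclusion of Theorem~\ref{main} holds for $m=2$.
\end{theorem}

The proof of Theorem~\ref{main} starts from an idea of Bahri and Coron: when there are many bubbles, their interaction dominates the Robin terms. We also use the sets of configurations on which $Q$ is not negative definite, which appear in the subcritical analysis of Bahri, Li and Rey \cite{BLR}. The new steps are as follows. For large $m$, $\Psi_m$ satisfies the Palais--Smale condition at every level. If it has no stable critical set, the region $\{Q\ge0\}$ has no compactly supported cohomology. This cohomology behaves like a polynomial of degree $\kappa$ in $m$. If it vanishes for $\kappa+1$ values of $m$, then its ``constant term'', the cohomology of a configuration space, vanishes as well, and this forces $\Omega$ to be contractible.

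Section~2 collects estimates for the Green function. Section~3 contains the finite-dimensional reduction and Section~4 the analysis of $\Psi_m$. Two topological lemmas are proved in Section~5, and the main results in Section~6. The choice of operator matters only in Lemma~\ref{green}. We prove that lemma for the spectral Laplacian in Section~2 and for the restricted one in Section~7.

\section{Preliminary results}

Let $d(x)=\dist(x,\partial\Omega)$ and, near $\partial\Omega$, let $\nu=\nabla d$. The derivative $\partial_\nu$ always acts on the first variable. Put $\gamma=1$ for the spectral operator and $\gamma=s$ for the restricted one. We use the known estimate
\begin{equation}\label{G}
G(x,y)\asymp|x-y|^{-N}\min\Big\{1,\frac{d(x)d(y)}{|x-y|^2}\Big\}^{\gamma};
\end{equation}
see \cite{Zh} for $s=1$, \cite{SV,So} for the spectral operator, and \cite{CS,Ku} for the restricted one.

Given $x_k\in\Omega$ with $d(x_k)\to0$, the \emph{blow-up at $x_k$} is the similarity of ratio $1/d(x_k)$ that sends $x_k$ to $e_n$ and its nearest boundary point to $0$. We write $\Omega_k,G_k,H_k$ for the transformed objects. The domains $\Omega_k$ converge to $\R^n_+=\{x_n>0\}$.

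\begin{lemma}\label{green}
\begin{enumerate}
\item[(a)] $0<H(x,y)\le Cd(x)^{-N}$ for $x\in\Omega$, $y\in\R^n$. The function $H$ is smooth in $\Omega\times\Omega$, and $|\nabla^jH(x,y)|\le C_j\min\{d(x),d(y)\}^{-N-j}$.
\item[(b)] $|\nabla_xG(x,y)|\le CG(x,y)/\min\{d(x),|x-y|\}$.
\item[(c)] In every blow-up, $H_k\to\varGamma-G_+$ in $C^1_{\rm loc}(\R^n_+\times\R^n_+)$, where
\[
G_+(x,y)=\varGamma(x,y)\,\vartheta\big(4x_ny_n/|x-y|^2\big)
\]
with $\vartheta$ positive and increasing. On the diagonal the limit equals $cx_n^{-N}$, with $c>0$.
\item[(d)] $d(x)\,\partial_\nu\log G(x,y)\to\gamma$ as $d(x)/|x-y|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof for the spectral Laplacian]
Let $P_t$ and $k_t$ be the heat kernels of $\Omega$ and of $\R^n$. Then $G$ and $\varGamma$ are their integrals against $c_st^{s-1}\di t$.

By the maximum principle, $0<k_t-P_t\le C(t+d(x)^2)^{-n/2}$. Extended by zero for $t\le0$, this difference solves $2\partial_t=\Delta_x+\Delta_y$ in $\R\times\Omega\times\Omega$. Interior estimates and integration in $t$ give (a).

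The ratio $P_t/k_t$ is the probability that a Brownian bridge stays in the domain. Almost surely, a bridge between points of $\R^n_+$ either stays in $\R^n_+$ or enters $\{x_n<0\}$. So the heat kernels of $\Omega_k$ converge pointwise to that of $\R^n_+$. Dominated convergence and (a) give (c), with $\vartheta(z)=1-(1+z)^{-N/2}$.

Davies' bound $P_t(x,y)\le C\min\{1,d(x)d(y)/t\}\,t^{-n/2}e^{-|x-y|^2/(Ct)}$ (see \cite{Da,SV}) and the inequality $d(x)\le d(y)+|x-y|$ imply
\[
P_t(x,y)\le Cd(y)\,t^{-(n+1)/2}e^{-|x-y|^2/(Ct)}.
\]
Apply Schauder estimates up to the boundary on cylinders of radius $c\min\{\sqrt t,|x-y|\}$ and integrate in $t$. With $\ell=|x-y|$ we obtain
\begin{equation}\label{schauder}
|\nabla_x^jG(x,y)|\le Cd(y)\,\ell^{-N-1-j},\qquad j=1,2.
\end{equation}
If $\ell\le d(x)/2$, then (b) follows from (a) and \eqref{G}. Otherwise $G\asymp d(x)d(y)\ell^{-N-2}$, and (b) follows from \eqref{schauder}. Finally, if $d(x)\le\ell/2$, Taylor's formula on the segment from $x$ to the nearest boundary point gives
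\[
|G-d(x)\partial_\nu G|\le Cd(x)^2d(y)\ell^{-N-3}\le C\,G\,d(x)/\ell .
\]
This proves (d).
\end{proof}

\begin{lemma}\label{normal}
We have $R\asymp d^{-N}$. There is $\delta>0$, below the radius of a tubular neighborhood of $\partial\Omega$, such that whenever $d(x)\le\delta$, $d(y)\ge d(x)$ and $y\ne x$,
\begin{equation}\label{mono}
d(x)\,\partial_\nu\log R(x)\le-\frac N2,\qquad d(x)\,\partial_\nu\log G(x,y)\ge-\frac N8 .
\end{equation}
\end{lemma}

\begin{proof}
The assertions on $R$ follow from Lemma~\ref{green}(c). For the last one, take $x_k,y_k$ with $d(y_k)\ge d(x_k)$ and $d(x_k)\to0$. It suffices to show that $\liminf d(x_k)\partial_\nu\log G(x_k,y_k)\ge0$. We may assume that $\ell_k=|x_k-y_k|/d(x_k)$ has a limit in $[0,\infty]$.

If the limit is $\infty$, we use (d). If it is finite and positive, then after blow-up $y_k$ subconverges to some $y\ne e_n$ with $y_n\ge1$. At $x=e_n$ we have $\partial_{x_n}|x-y|\le0$, so $\partial_{x_n}G_+\ge0$, and we use (c).

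If the limit is $0$, Taylor's formula for $d$ gives $\nu(x_k)\cdot(x_k-y_k)\le C|x_k-y_k|^2$, so $\partial_\nu\varGamma\ge-C\varGamma$. By (a) we get $d(x_k)\partial_\nu\log G\ge-Cd(x_k)-C\ell_k^N\to0$.
\end{proof}

Fix this $\delta$ and put $X=\{x\in\Omega:d(x)\ge\delta\}$. It is a compact manifold with boundary. The maps $r_t(x)=x+(t-d(x))_+\nu(x)$, $0\le t\le\delta$, deform $\Omega$ onto $X$, and $r=r_\delta$ is Lipschitz. Let $\kappa$ be the least integer such that
\begin{equation}\label{kappa}
\kappa G_0>R_0,\qquad\text{where } G_0=\inf_{X\times X}G>0,\quad R_0=\max_XR .
\end{equation}
For $(\xi,\Lambda)\in\D_m$, write $r\xi=(r(\xi_i))_i$ and $\hat\Lambda_i=\Lambda_i\big(R(\xi_i)/R(r(\xi_i))\big)^{1/4}$.

\begin{lemma}\label{retract}
If $r\xi\in F_m(X)$, then $Q(r\xi,\hat\Lambda)\ge Q(\xi,\Lambda)$.
\end{lemma}

\begin{proof}
Move the points along $r_t$, keeping $b_i=\Lambda_iR(\xi_i)^{1/4}$ constant. They remain distinct because $r\circ r_t=r$. We have
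\[
Q=\sum_{i\ne j}\frac{G(\xi_i,\xi_j)}{R(\xi_i)^{1/4}R(\xi_j)^{1/4}}\,b_ib_j-\sum_iR(\xi_i)^{1/2}b_i^2 .
\]
A point moves at time $t$ only if it is at distance $t$ from $\partial\Omega$, and all the other points are then at distance at least $t$. By \eqref{mono}, the coefficients of the first sum do not decrease and those of the second do not increase.
\end{proof}

\section{The finite-dimensional reduction}

The next result is due to \cite{dPFM1,dPFM2} for $s=1$ and to \cite{DLS} for $s<1$. The $C^1$ estimate in the variables $\xi$ is delicate when $N$ or $s$ is small, so we give a proof valid for all $n>2s$. It computes the gradient of the reduced energy by a Pohozaev identity, a device used in reductions by other authors, see for instance \cite{PWY}.

\begin{proposition}\label{reduction}
If $\A$ is a stable critical set of $\Psi_m$, then for small $\ep>0$ problem \eqref{P} has a solution satisfying \eqref{profile}, with $\dist((\xi_\ep,\Lambda_\ep),\A)\to0$.
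\end{proposition}

\begin{proof}
Let $(\xi,\Lambda)$ range over a connected, smoothly bounded open set $O'\Subset\D_m$ containing $\A$. All estimates are uniform in $O'$. Put
\begin{gather*}
\Omega_\ep=\ep^{-1/N}\Omega,\qquad \xi_i'=\ep^{-1/N}\xi_i,\qquad \lambda_i=(\beta\Lambda_i^2)^{1/N},\qquad w_i=w_{\lambda_i,\xi_i'},\\
\rho(x)=\sum_i(1+|x-\xi_i'|)^{-N},\qquad \|v\|=\sup_{\Omega_\ep}|v|/\rho .
\end{gather*}
Let $G_\ep$ be the operator on $C(\overline{\Omega_\ep})$ with kernel $\ep G(\ep^{1/N}x,\ep^{1/N}y)$. Since $\varGamma*(1+|x|)^{-n-s}\le C(1+|x|)^{-N}$, we have the following.
\begin{itemize}
\item[(K)] If $|h|\le C\rho^{p^*}$, then $\|G_\ep h\|\le C'$. If moreover $h(\xi_i'+\cdot)\to0$ locally uniformly for each $i$, then $\|G_\ep h\|\to0$.
\end{itemize}
Let $\bar v=G_\ep\sum_iw_i^{p^*}$. Then $0\le\sum_iw_i-\bar v\le C\ep$. Indeed, $w_i-G_\ep w_i^{p^*}\le C\ep$ by Lemma~\ref{green}(a) where $d(\ep^{1/N}x)\ge d(\xi_i)/2$, and elsewhere $w_i\le C\ep$.

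\emph{Step 1: the projected problem.} Let $z_0=\frac N2w+x\cdot\nabla w$ and $z_k=\partial_kw$ for $1\le k\le n$. These span the bounded solutions of $(-\Delta)^sz=p^*w^{p^*-1}z$ (see \cite{DdPS}; this is classical for $s=1$). Let $Z_k=\chi z_k$, where $\chi\ge0$ is a radial cutoff function with $\chi(0)=1$. The matrix $(\int Z_kz_l)$ is diagonal and invertible. Set $Z_{ik}=\lambda_i^{-(n+2s)/2}Z_k((x-\xi_i')/\lambda_i)$, so that $\int Z_{ik}w_i$ does not depend on the parameters. We look for a zero of
\[
\mathcal F(v,c)=\Big(v-G_\ep f,\ \Big(\int Z_{ik}(v-w_i)\Big)_{i,k}\Big),\qquad f=v_+^p+\sum_{i,k}c_{ik}Z_{ik}.
\]
By (K), $\mathcal F(\bar v,0)\to0$, and $D\mathcal F$ is uniformly continuous on bounded sets, uniformly in $\ep$. The operator $D\mathcal F(\bar v,0)$ is Fredholm of index zero.

We claim that it has a uniformly bounded inverse. Otherwise, along some sequence $\ep\to0$, there are $(\phi,c)$ of norm one with $D\mathcal F(\bar v,0)(\phi,c)\to0$. Translate to $\xi_i'$ and rescale by $\lambda_i$. By the equicontinuity of Riesz potentials of bounded functions and Lemma~\ref{green}(a), a subsequence converges locally uniformly to a solution of
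\[
\phi_i=\varGamma*\Big(p^*w^{p^*-1}\phi_i+\sum_kc_{ik}Z_k\Big),\qquad\int Z_k\phi_i=0,\qquad|\phi_i|\le C(1+|x|)^{-N}.
\]
Multiplying by $p^*w^{p^*-1}z_l$ and integrating gives $c_{ik}=0$. Nondegeneracy then gives $\phi_i=0$. By (K) we get $\|\phi\|\to0$, a contradiction.

Hence $\mathcal F$ has a unique zero $(v,c)$ in a ball of fixed radius about $(\bar v,0)$, and $\|v-\bar v\|+|c|\to0$. It depends on $(\xi,\Lambda)$ in a $C^1$ way by the implicit function theorem. By the usual bootstrap for Riesz potentials, $v$ and $f$ are $C^1$ in the interior of $\Omega_\ep$.

\emph{Step 2: the reduced energy.} Define
\[
J(\xi,\Lambda)=\frac12\int fv-\frac1{p+1}\int v_+^{p+1}.
\]
A dot denotes the derivative in the direction $\dot\xi_i=\eta_i$, $\dot\lambda_i=\tau_i\lambda_i$. Thus $\dot\Lambda_i=\frac N2\tau_i\Lambda_i$. Choose $V\in C_c^\infty(\Omega;\R^n)$ equal to $\eta_i+\tau_i(x-\xi_i)$ on a small ball $B_i$ about $\xi_i$, for each $i$. Put
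\[
V_\ep(x)=\ep^{-1/N}V(\ep^{1/N}x),\qquad \T v=V_\ep\cdot\nabla v+\frac{\divr V_\ep}{p^*+1}\,v .
\]
Note that $n/(p^*+1)=N/2$. Differentiating the constraints and integrating by parts gives $\int Z_{ik}\dot v=-\int Z_{ik}\T v$. Since $G_\ep$ is symmetric,
\begin{equation}\label{Jdot}
\dot J=\int(f-v_+^p)\dot v=-\sum_{i,k}c_{ik}\int Z_{ik}\T v=\int v_+^p\,\T v-\int f\,\T v .
\end{equation}
Take in turn $(\eta_i,\tau_i)=(0,1)$ and $(\ep^{1/N}e_l,0)$, with all other components zero. The resulting matrix $(\int Z_{ik}\T v)$ is asymptotically diagonal and invertible. So $c=0$ at every critical point of $J$, and then $v=G_\ep v_+^p>0$.

Now fix $(\eta,\tau)$. Integration by parts gives
\[
\int v_+^p\,\T v=\frac{\ep}{(p^*+1)(p+1)}\int(\divr V_\ep)\,v_+^{p+1}=\ep\omega\sum_i\frac{\dot\Lambda_i}{\Lambda_i}+o(\ep).
\]
Let $\hat f(x)=\ep^{-n/N}f(\ep^{-1/N}x)$. Push $\hat f\di x$ forward by the flow of $V$ and differentiate $\iint G\hat f\hat f$, before and after changing variables. This yields
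\begin{gather*}
\int f\,\T v=\frac\ep2\iint_{\Omega\times\Omega}\mathcal G(x,y)\hat f(x)\hat f(y)\di x\di y,\\
\mathcal G=\Big(V(x)\cdot\nabla_x+V(y)\cdot\nabla_y+\frac{\divr V(x)+\divr V(y)}{p^*+1}\Big)G .
\end{gather*}
By Lemma~\ref{green}, $|\mathcal G|\le C|x-y|^{-N}$. On $B_i\times B_i$ the contribution of $\varGamma$ to $\mathcal G$ vanishes, so $\mathcal G$ is smooth on every $B_i\times B_j$.

Moreover, $\hat f$ is bounded in $L^1$, tends to zero uniformly away from the points $\xi_i$, and converges weakly to $\alpha\beta^{1/2}\sum_i\Lambda_i\delta_{\xi_i}$. The double integral therefore tends to $\omega\sum_{i,j}\mathcal G(\xi_i,\xi_j)\Lambda_i\Lambda_j=\omega\dot Q$. By \eqref{Jdot}, $\nabla J/(\omega\ep)\to\nabla\Psi_m$ uniformly in $O'$.

\emph{Step 3: conclusion.} After subtracting a constant, $J/(\omega\ep)\to\Psi_m$ in $C^1(O')$. By stability, $J$ has critical points that approach $\A$ as $\ep\to0$. For these,
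\[
u_\ep(x)=\ep^{-2s/(N(p-1))}v(\ep^{-1/N}x)
\]
solves \eqref{P}. The prefactor is $(1+o(1))\ep^{-1/2}$, and $v=(1+o(1))\sum_iw_i+O(\ep)$. This gives \eqref{profile}.
\end{proof}

\section{The reduced functional}

We write $\Psi=\Psi_m$ and give $\Omega^m\times(0,\infty)^m$ the Riemannian metric
\[
\sum_iR(\xi_i)^{2/N}|\mathrm d\xi_i|^2+\sum_i\Lambda_i^{-2}\mathrm d\Lambda_i^2 .
\]
It is complete, because $R^{1/N}\asymp1/d$. Since $\Psi\to-\infty$ at collisions, each set $\{\Psi\ge a\}\subset\D_m$ is complete too.

\begin{lemma}[Palais--Smale condition]\label{PS}
Let $m=2$ or $m>2\kappa(1+1/N)$. Every sequence along which $\Psi$ is bounded and $|\nabla\Psi|\to0$ has a subsequence that converges in $\D_m$.
\end{lemma}

\begin{proof}
We omit the index of the sequence and pass to subsequences freely. Put
\[
d_i=d(\xi_i),\qquad h_i=R(\xi_i)\Lambda_i^2,\qquad e_{ij}=G(\xi_i,\xi_j)\Lambda_i\Lambda_j=g(\xi_i,\xi_j)\sqrt{h_ih_j},
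\]
where $g(x,y)=G(x,y)/\sqrt{R(x)R(y)}$. Since $\Lambda_i\partial_{\Lambda_i}\Psi\to0$,
\begin{equation}\label{balance}
\sum_{j\ne i}e_{ij}=h_i+1+o(1).
\end{equation}
Summing over $i$ gives $Q\to m$. As $\Psi$ is bounded,
\begin{equation}\label{prod}
\Lambda_1\cdots\Lambda_m\asymp1 .
\end{equation}
Let $T$ be the set of indices with $h_i\to\infty$, the other $h_j$ being bounded. For $j\notin T$ we have
\begin{equation}\label{small}
\Lambda_j\le Cd_j^{N/2},\qquad e_{jl}\le C\quad\text{for all }l\neq j .
\end{equation}
If $T=\emptyset$, then \eqref{prod} and \eqref{small} give $\Lambda_j\asymp1$, $d_j\ge c$ and $G(\xi_j,\xi_l)\le C$. The sequence is then relatively compact. We assume $T\ne\emptyset$ and derive a contradiction.

\emph{The points $\xi_i$ with $i\in T$ lie in $X$.} Let $i\in T$ have the smallest $d_i$ among the indices in $T$, and suppose that $d_i<\delta$. Let $\C$ be the set of $j$ with $|\xi_j-\xi_i|/d_i\to0$, this ratio being bounded below for $j\notin\C$.

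For $j\in T\setminus\{i\}$, \eqref{balance} gives $e_{ij}\le\min\{h_i,h_j\}+2$, so $g(\xi_i,\xi_j)$ is bounded. For $j\in\C\setminus\{i\}$ we have $g(\xi_i,\xi_j)\to\infty$ by \eqref{G}. Hence $\C\cap T=\{i\}$.

Move all the points $\xi_j$, $j\in\C$, with the same velocity $d_i\nu(\xi_i)$, keeping every $h_j$ fixed. By Lemma~\ref{green}(a), the derivatives of $\log R(\xi_j)$ and $\log\Lambda_j$ are bounded, so this tangent vector has bounded length. The derivative of each $\log g(\xi_j,\xi_l)$ is also bounded. If exactly one of $j,l$ is in $\C$, this follows from Lemma~\ref{green}(b). If both are, then $\varGamma(\xi_j,\xi_l)$ is unchanged, the derivative of $H$ is $O(d_i^{-N})$, and $G\ge cd_i^{-N}$.

By \eqref{small}, pairs with an index outside $T$ thus contribute $O(1)$ to the derivative of $\Psi$. By \eqref{mono}, $d_i\partial_\nu\log g(\xi_i,\xi_l)\ge N/8$ for $l\in T\setminus\{i\}$. Therefore
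\[
\dot\Psi\le-\frac N8\sum_{l\in T\setminus\{i\}}e_{il}+O(1)=-\frac N8h_i+O(1)\to-\infty,
\]
which contradicts $|\nabla\Psi|\to0$.

\emph{Conclusion.} It follows that $\Lambda_i\to\infty$ for $i\in T$. If $m=2$, then \eqref{balance} forces $T=\{1,2\}$, contradicting \eqref{prod}.

In general, apply \eqref{balance} to the index $i\in T$ with the smallest $\Lambda_i$. It gives $(|T|-1)G_0\Lambda_i^2\le R_0\Lambda_i^2+2$, so $|T|\le\kappa$ by \eqref{kappa}. Let $A=\max_{i\in T}\Lambda_i$. By \eqref{G}, $G(x,y)\ge c\,d(y)$ for $x\in X$. So for $j\notin T$, \eqref{small} gives both $\Lambda_j\le C/(Ad_j)$ and $\Lambda_j\le Cd_j^{N/2}$. Hence $\Lambda_j\le CA^{-N/(N+2)}$, and
\[
\Lambda_1\cdots\Lambda_m\le CA^{\kappa-(m-\kappa)N/(N+2)}\to0,
\]
because $m>2\kappa(1+1/N)$. This again contradicts \eqref{prod}.
\end{proof}

\begin{lemma}\label{deform}
Let $m$ be as in Lemma~\ref{PS}, and suppose that $\Psi$ has no stable critical set. For any $a<b$ there is a homotopy $\sigma_t:\D_m\to\D_m$, $0\le t\le1$, such that $\sigma_0=\mathrm{id}$, $\sigma_t=\mathrm{id}$ on $\{\Psi\le a-4\}$, and $\sigma_1(\{\Psi\le b\})\subset\{\Psi\le a\}$.
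\end{lemma}

\begin{proof}
The set $\A$ of critical points in $\mathcal S=\{a-4\le\Psi\le b+4\}$ is compact and is not stable. So there is an open set $O$, with $\A\subset O\Subset\D_m$, on which $\Psi$ is a $C^1$ limit of functions $\Phi$ without critical points.

Take $\chi\in C_c^\infty(O)$ equal to $1$ on a compact neighborhood $O_1$ of $\A$, and put $\tilde\Psi=\Psi+\chi(\Phi-\Psi)$. (If $\A$ is empty, take $\tilde\Psi=\Psi$.) By Lemma~\ref{PS}, $|\nabla\Psi|$ is bounded below on $\mathcal S\setminus O_1$. For $\Phi$ close enough to $\Psi$, it follows that $|\tilde\Psi-\Psi|<1$ and that $|\nabla\tilde\Psi|$ is bounded below on the complete set $\mathcal S$. A negative pseudo-gradient flow of $\tilde\Psi$, cut off outside $\{a-2\le\tilde\Psi\le b+2\}$, carries $\{\tilde\Psi\le b+1\}$ into $\{\tilde\Psi\le a-1\}$ in finite time.
\end{proof}

From now on $H_c^*(\cdot\,;L)$ denotes sheaf cohomology with compact supports. A \emph{local system} $L$ is a locally constant sheaf of vector spaces, of any dimension, over a field $\F$. We denote its pullbacks by the same letter, and refer to \cite{Br} for the standard properties. Let $\Sp$ be the set of unit vectors in $[0,\infty)^m$ and $\Sp^\circ$ the subset of those with positive entries. Define
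\[
W_m=\{(\xi,\Lambda)\in F_m(X)\times\Sp^\circ: Q(\xi,\Lambda)\ge0\}.
\]

\begin{proposition}\label{vanish}
Let $m>2\kappa(1+1/N)$, and suppose that $\Psi_m$ has no stable critical set. Then $H_c^*(W_m\times X^l;L)=0$ for every $l\ge0$ and every local system $L$ on $X^{m+l}$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the complement of $F_m(X)\times\Sp^\circ\times(0,\infty)$ in $X^m\times\Sp\times[0,\infty]$. Put $W'=W_m\times(0,\infty)$ and $\Y=W'\cup\Sigma$. Both $\Sigma$ and $\Y$ are compact.

\emph{Step 1: a map $\iota:W'\to\D_m$ with $\Psi\circ\iota\to-\infty$ at infinity.} For $\Lambda\in\Sp$, let $A$ be its largest entry and $A'$ its $(\kappa+1)$-st largest entry. For $0\le t\le1$ put
\[
\Lambda_i^*=\min\{\Lambda_i,A'\},\qquad\Lambda_i^t=\big(\Lambda_i^2+t(\Lambda_i^*)^2\big)^{1/2},\qquad\theta_t(\Lambda)=\Lambda^t/|\Lambda^t| .
\]
This is continuous in $(t,\Lambda)$, and $\Lambda_i\le\Lambda_i^t\le\sqrt2\Lambda_i$.

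Let $(\xi,\Lambda)\in W_m$. At least $\kappa+1$ entries of $\Lambda^*$ equal $A'$, so \eqref{kappa} gives
\[
Q(\xi,\Lambda^*)\ge(\kappa G_0-R_0)A'\sum_i\Lambda_i^*\ge cA'^2 .
\]
By the Cauchy--Schwarz inequality, $\Lambda_i^t\Lambda_j^t\ge\Lambda_i\Lambda_j+t\Lambda_i^*\Lambda_j^*$. Hence $(\xi,\theta_t(\Lambda))\in W_m$. For $t=1$ and the pair of entries $A,A'$, the left side of this inequality exceeds the right side by at least $(\sqrt2-1)AA'-A'^2$. Therefore
\[
Q(\xi,\Lambda^1)\ge cA'^2+2G_0\big((\sqrt2-1)AA'-A'^2\big)_+\ge c'A',
\]
where we used $A\ge m^{-1/2}$.

Write $\theta=\theta_1(\Lambda)$ and
\[
E(\xi,\Lambda)=\sum_i\log\theta_i-\frac m2\log Q(\xi,\theta).
\]
Since $\Lambda_1\cdots\Lambda_m\le A'^{\,m-\kappa}$, we get
\[
E\le C+\Big(1-\frac m{2(m-\kappa)}\Big)\sum_i\log\Lambda_i .
\]
The coefficient is positive because $m>2\kappa$. So $E\to-\infty$ uniformly as $\min_i\Lambda_i\to0$. If $\min_i\Lambda_i$ stays bounded below and two points collide, then $Q(\xi,\theta)\to\infty$, and again $E\to-\infty$. Define
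\[
\iota(\xi,\Lambda,q)=\big(\xi,\sqrt{q/Q(\xi,\theta)}\;\theta\big).
\]
Then $\Psi\circ\iota=E-\frac q2+\frac m2\log q$. So every superlevel set of $\Psi\circ\iota$ is compact in $W'$, and $\Psi\circ\iota\le b$ for some $b$.

\emph{Step 2: a map $\Pi:\D_m\to\Y$.} Put
\[
\Pi(\xi,\Lambda)=\big(r\xi,\ \hat\Lambda/|\hat\Lambda|,\ \max\{Q(\xi,\Lambda),0\}\big).
\]
It takes values in $\Y$ by Lemma~\ref{retract}. We claim that $\Psi$ is bounded below on $\Pi^{-1}(K)$ for each compact $K\subset W'$.

On that set the points $\xi_i$ are uniformly separated, $Q\asymp1$, and the numbers $b_i=\Lambda_iR(\xi_i)^{1/4}$ are comparable to one another. Since $Q>0$ and $\Lambda_j\le Cb_j$,
\[
R(\xi_i)^{1/2}b_i^2=R(\xi_i)\Lambda_i^2\le C\max_j\Lambda_j^2\le Cb_i^2 .
\]
Thus $R(\xi_i)\le C$, and the $\Lambda_i$ are comparable to one another. As $Q\ge c$, they are bounded below. This proves the claim.

\emph{Step 3: conclusion.} Let $\Oo$ be a closed neighborhood of $\Sigma$ in $\Y$. By Step 2, $\Pi(\{\Psi\le a\})\subset\Oo$ for some $a<b$. Let $\sigma_t$ be given by Lemma~\ref{deform}.

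The maps $(\xi,\Lambda,q)\mapsto(\xi,\theta_t(\Lambda),q)$ form a homotopy of the pair $(\Y,\Sigma)$ that starts at the identity. Its final map equals $\Pi\circ\iota$ on $W'$. We continue it by $\Pi\circ\sigma_t\circ\iota$. By Step 1, this second homotopy is stationary outside a compact subset of $W'$, so it extends continuously to $\Y$. Its final map takes values in $\Oo$.

Hence the inclusion $(\Y,\Sigma)\to(\Y,\Oo)$ is homotopic, through maps of pairs, to a map into $\Oo$. The same holds after multiplying by $X^l$. So the restriction
\[
H^*(\Y\times X^l,\Oo\times X^l;L)\to H^*(\Y\times X^l,\Sigma\times X^l;L)=H_c^*(W'\times X^l;L)
\]
is zero. By continuity of sheaf cohomology, the group on the right is the direct limit over $\Oo$ of the groups on the left. It therefore vanishes. The factor $(0,\infty)$ in $W'$ only shifts degrees by one.
\end{proof}

\section{Two topological lemmas}

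For a simple graph $\mathfrak g$ with $v$ vertices, let $X_{\mathfrak g}\subset X^v$ be the set where $\xi_i\ne\xi_j$ for every edge $ij$. Given an edge $e$, let $\mathfrak g-e$ and $\mathfrak g/e$ be the simple graphs obtained by deleting and by contracting it. Then $X_{\mathfrak g}$ is open in $X_{\mathfrak g-e}$, and its complement is $X_{\mathfrak g/e}$. As in \cite{EH}, this gives an exact sequence, for any coefficients,
\begin{equation}\label{dc}
H_c^{j-1}(X_{\mathfrak g/e})\to H_c^j(X_{\mathfrak g})\to H_c^j(X_{\mathfrak g-e})\to H_c^j(X_{\mathfrak g/e}).
\end{equation}

\begin{lemma}\label{conf}
If $X$ is not contractible, then for every $M\ge1$ there is a local system $L$ on $X^M$ with $H_c^*(F_M(X);L)\ne0$.
\end{lemma}

\begin{proof}
Let $k\le n$ be the largest integer such that $H^k(X;L_0)\ne0$ for some field and some local system $L_0$ on $X$. Then $k\ge1$. If $X$ is simply connected, this follows from the theorems of Hurewicz and Whitehead. If not, $X$ has a covering $\pi:\hat X\to X$ whose fundamental group is cyclic and nontrivial, and $H^1(X;\pi_*\F)=H^1(\hat X;\F)\ne0$ for a suitable field $\F$.

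Use coefficients of the form $L_1\boxtimes\dots\boxtimes L_v$ on $X^v$. This class is preserved by restriction to a diagonal. Since $X$ is a finite complex, the K\"unneth formula holds, and it shows that $H^j(X^v)=0$ for $j>kv$. By \eqref{dc} and induction on the number of edges, $H_c^j(X_{\mathfrak g})=0$ for $j>kv$.

In particular $H_c^{kv}(X_{\mathfrak g/e})=0$, because $kv>k(v-1)$. So $H_c^{kv}(X_{\mathfrak g})\to H_c^{kv}(X_{\mathfrak g-e})$ is onto. Apply this repeatedly, starting from the complete graph, with $L=L_0\boxtimes\dots\boxtimes L_0$. We find that $H_c^{kM}(F_M(X);L)$ maps onto $H^k(X;L_0)^{\otimes M}\ne0$.
\end{proof}

Write $[M]=\{1,\dots,M\}$. For $T=\{i_1<\dots<i_k\}\subset[M]$, let $e_T$ be a symbol of degree $-k$, with the Koszul differential
\[
\partial e_T=\sum_{i\in T}\epsilon(i,T)e_{T\setminus\{i\}},\qquad\epsilon(i_l,T)=(-1)^{l-1}.
\]
The next lemma is a homological version of the fact that a polynomial of degree at most $\kappa$ with $\kappa+1$ roots vanishes at $0$.

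\begin{lemma}\label{poly}
Let $1\le\kappa<m_0<\dots<m_\kappa<M$. For $T\subset[M]$, let $D_T$ be cochain complexes over $\F$ such that $D_T$ is a subcomplex of $D_{T'}$ when $T'\subset T$, and $D_T=0$ when $|T|>\kappa$. Suppose that the total complex
\[
E_S=\bigoplus_{T\subset S}e_T\otimes D_T
\]
is acyclic whenever $|S|\in\{m_0,\dots,m_\kappa\}$. Then $D_\emptyset$ is acyclic.
\end{lemma}

\begin{proof}
Let $\Pp$ be the simplicial complex whose vertices are these sets $S$ and whose simplices are the chains under inclusion. For $|T|\le\kappa$, let $\Nn_T$ be the subcomplex spanned by the vertices $S\not\supset T$. Then $\Nn_\emptyset=\emptyset$, and $\Nn_T$ increases with $T$.

We use the rank selection theorem \cite{St}: if a simplicial complex is Cohen--Macaulay, then the order complex of its faces of $\kappa+1$ prescribed cardinalities, none exceeding that of the facets, has no reduced homology below degree $\kappa$. The proper subsets of $[M]$ form the boundary of a simplex. For $T\neq\emptyset$, the subsets not containing $T$ form a union of facets of that boundary. Both complexes are shellable, hence Cohen--Macaulay. It follows that
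\[
H_j(\Pp,\Nn_T;\F)=0\qquad\text{for }j<\kappa,\quad1\le|T|\le\kappa .
\]
Let $z_\emptyset$ be a vertex of $\Pp$. By induction on $|T|\le\kappa$ we can choose relative chains $z_T\in C_{|T|}(\Pp,\Nn_T)$ with
\[
\partial z_T=\sum_{i\in T}\epsilon(i,T)z_{T\setminus\{i\}}\pmod{\Nn_T},
\]
since the right side is a relative cycle of degree less than $\kappa$.

Consider the total complex
\[
\mathcal H=\bigoplus_{|T|\le\kappa}e_T\otimes C^*(\Pp,\Nn_T)\otimes D_T .
\]
A simplex of $\Pp$ lies outside $\Nn_T$ exactly when its largest vertex contains $T$. Filter $\mathcal H$ by the degree in $C^*(\Pp)$. The filtration is finite, and each graded piece is a direct sum of shifts of complexes $E_S$, one for each simplex, with $S$ its largest vertex. Hence $\mathcal H$ is acyclic.

The map $x\mapsto e_\emptyset\otimes1\otimes x$ is a chain map $D_\emptyset\to\mathcal H$. Define $\mathcal H\to D_\emptyset$ by
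\[
e_T\otimes c\otimes x\longmapsto(-1)^{|T|(|T|-1)/2}\langle c,z_T\rangle\,x,
\]
the pairing being zero unless $c$ has degree $|T|$. By the formula for $\partial z_T$, the contributions of the Koszul differential and of the coboundary of $c$ cancel. So this is a chain map too. The composite is the identity of $D_\emptyset$, which is therefore acyclic.
\end{proof}

\section{Proof of the main results}

\subsection{Solutions with many bubbles}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{reduction}, it suffices to find the stable critical sets. Suppose, for a contradiction, that there are integers $2\kappa(1+1/N)<m_0<\dots<m_\kappa$ such that no $\Psi_{m_j}$ has a stable critical set. Put $M=m_\kappa+1$ and $B=F_M(X)$. Since $X$ is homotopy equivalent to $\Omega$, Lemma~\ref{conf} provides a local system $L$ on $X^M$ with $H_c^*(B;L)\ne0$.

For $T\subset[M]$, define
\[
Y_T=\{(\xi,\Lambda)\in B\times[0,\infty)^M:\ |\Lambda|=1,\ \Lambda_i=0\text{ for }i\notin T,\ Q(\xi,\Lambda)\ge0\}.
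\]
The projection $\pi:Y_T\to B$ is proper. So $I_T=\pi(Y_T)$ is closed and $U_T=B\setminus I_T$ is open. The sets $U_T$ decrease as $T$ grows, and $U_\emptyset=B$. If $|T|>\kappa$, then \eqref{kappa} shows that $Q>0$ for equal weights supported on $T$, so $U_T=\emptyset$.

Take a c-soft resolution $\mathcal I^\bullet$ of $L$ on $B$. Let $D_T$ be the complex of its sections with compact support in $U_T$. It computes $H_c^*(U_T;L)$. We shall show that $E_S$ is acyclic whenever $|S|=m\in\{m_0,\dots,m_\kappa\}$. Lemma~\ref{poly} then gives $H_c^*(B;L)=0$, the desired contradiction.

\emph{Step 1.} Let $Y_S^\circ\subset Y_S$ be the part where $\Lambda_i>0$ for all $i\in S$. We claim that $H_c^*(Y_S^\circ;L)=0$.

Let $\mathfrak g$ be any graph whose vertex set contains $S$ and in which all pairs in $S$ are edges. Put
\[
W_{\mathfrak g}=\{(\xi,\Lambda)\in X_{\mathfrak g}\times\Sp^\circ:((\xi_i)_{i\in S},\Lambda)\in W_m\}.
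\]
If $\mathfrak g$ has no other edges, then $W_{\mathfrak g}=W_m\times X^l$, and Proposition~\ref{vanish} gives $H_c^*(W_{\mathfrak g})=0$ for every local system on $X^{m+l}$. If $e$ is another edge, at most one of its endpoints lies in $S$. Then $\mathfrak g-e$ and $\mathfrak g/e$ are graphs of the same kind with fewer edges, and \eqref{dc} holds with $W$ in place of $X$. By induction, $H_c^*(W_{\mathfrak g})=0$ for all such $\mathfrak g$ and all local systems on the corresponding power of $X$. The complete graph on $[M]$ gives the claim.

\emph{Step 2.} For a locally closed set $Z$, let $L_Z$ be the restriction of $L$ to $Z$, extended by zero. Consider the complexes of sheaves
\[
\mathcal K^Y=\bigoplus_{T\subset S}e_T\otimes L_{Y_T},\qquad
\mathcal K^I=\bigoplus_{T\subset S}e_T\otimes L_{I_T},\qquad
\mathcal K^U=\bigoplus_{T\subset S}e_T\otimes L_{U_T}.
\]
The first lives on $Y_S$ and the other two on $B$. The Koszul differential acts by restriction in the first two and by inclusion in the third.

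At a point of $Y_S$ where $\Lambda$ has support $S_0$, the stalk of $\mathcal K^Y$ is the sum over $S_0\subset T\subset S$. It is acyclic unless $S_0=S$. Thus $\mathcal K^Y$ is quasi-isomorphic to a shift of $L_{Y_S^\circ}$. By Step 1, its hypercohomology with compact supports vanishes.

For fixed $\xi$, the function $Q$ is concave in the variables $\Lambda_1^2,\dots,\Lambda_M^2$, because $G>0$ and the geometric mean is concave. In these variables the fibers of $\pi:Y_T\to I_T$ are nonempty compact convex sets. By proper base change, the natural map $L_{I_T}\to R\pi_*L_{Y_T}$ is a quasi-isomorphism for every $T$. Hence $\mathcal K^I$ has no hypercohomology with compact supports either.

Finally, there is an exact sequence
\[
0\to\mathcal K^U\to\bigoplus_{T\subset S}e_T\otimes L\to\mathcal K^I\to0,
\]
whose middle term is acyclic because $S\neq\emptyset$. So the hypercohomology with compact supports of $\mathcal K^U$ vanishes. It is computed by $E_S$, which is therefore acyclic.
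\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Apply Theorem~\ref{main} to $k$ different large values of $m$. By \eqref{profile}, $\int_\Omega u_\ep^{p^*+1}\to m\int_{\R^n}w^{p^*+1}$. So the $k$ solutions are distinct when $\ep$ is small.
\end{proof}

\subsection{Two-bubble solutions}

\begin{proof}[Proof of Theorem~\ref{two}]
By Proposition~\ref{reduction}, it suffices to show that $\Psi_2$ has a stable critical set. Suppose that it has none. We use singular cohomology with integer coefficients. Let $\zeta\in H^k(\Omega)$ have nonzero restriction to $\M$.

For small $c>0$, the projections $\pi_1,\pi_2:\Omega^2\to\Omega$ are homotopic on $\Oo_1=\{|\xi_1-\xi_2|<c\}$: apply $r_t$, and then use the segment from $r(\xi_1)$ to $r(\xi_2)$. So $\pi_2^*\zeta-\pi_1^*\zeta$ lifts to $H^k(\Omega^2,\Oo_1)$. Take the cross product of a lift with a generator of $H^1([0,\infty],\Oo_2)$, where $\Oo_2=[0,1)\cup(2,\infty]$. We obtain a class
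\[
\Theta\in H^{k+1}(\Omega^2\times[0,\infty],\Oo),\qquad\Oo=(\Oo_1\times[0,\infty])\cup(\Omega^2\times\Oo_2).
\]
The map of pairs
\[
h_0:(\M\times[0,\infty],\M\times\{0,\infty\})\to(\Omega^2\times[0,\infty],\Oo),\qquad h_0(x,q)=(x_0,x,q),
\]
pulls $\Theta$ back to the suspension of $\zeta|_\M$. Hence $h_0^*\Theta\neq0$.

Put $\Pi(\xi,\Lambda)=(\xi,\max\{Q,0\})$. If $\Pi(\xi,\Lambda)\notin\Oo$, then $1\le Q\le2$ and $G(\xi_1,\xi_2)\le C$, so $\Lambda_1\Lambda_2$ is bounded below. Thus $\Pi(\{\Psi_2\le a\})\subset\Oo$ for all very negative $a$.

For $x\in\M\setminus\{x_0\}$ and $0<q<\infty$, let $\iota(x,q)=(\xi,\Lambda)$, where
\[
\xi=(x_0,x),\qquad\Lambda_i^2=\frac{q}{2(g(x_0,x)-1)R(\xi_i)} .
\]
Here $g$ is as in Lemma~\ref{PS}, and $g(x_0,x)>1$ by hypothesis. Then $\Pi\circ\iota=h_0$ and
\[
\Psi_2\circ\iota=-\tfrac q2+\log q-\log(g(x_0,x)-1)+O(1).
\]
This function is bounded above by some $b$ and has compact superlevel sets. With $\sigma_t$ from Lemma~\ref{deform}, the maps $\Pi\circ\sigma_t\circ\iota$ therefore extend to a homotopy of pairs from $h_0$ to a map into $\Oo$. So $h_0^*\Theta=0$, a contradiction.
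\end{proof}

\section{The case of the restricted fractional Laplacian}

It remains to prove Lemma~\ref{green} for this operator. Suppose that $u\ge0$ in $\R^n$ and that $u$ is $s$-harmonic in $B_\ell(x)$. Differentiating the Poisson kernel of a ball gives
\begin{equation}\label{poisson}
|\nabla^ju(x)|\le C_j\ell^{-j}u(x).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{green} for the restricted fractional Laplacian]
The function $H(x,\cdot)$ is $s$-harmonic in $\Omega$ and equals $\varGamma(x,\cdot)$ outside. So $0<H\le Cd(x)^{-N}$. By \eqref{poisson} and symmetry, the bounds in (a) hold for all derivatives in $x$ alone and in $y$ alone. The mixed derivatives are then controlled by interior estimates for the elliptic operators $\Delta_x^j+\Delta_y^j$. Part (b) is \eqref{poisson} applied to $G(\cdot,y)$.

For (c), recall Riesz's formula \cite{BGR}. The Green function of the ball $B_\ell(x_*)$, and that of its exterior, is $\varGamma(x,y)\vartheta(z)$, where
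\[
z=\frac{(\ell^2-|x-x_*|^2)(\ell^2-|y-x_*|^2)}{\ell^2|x-y|^2},\qquad\vartheta(z)=c\int_0^z\frac{t^{s-1}}{(1+t)^{n/2}}\di t,\qquad\vartheta(\infty)=1 .
\]
The domain $\Omega_k$ lies between $B_{\ell_k}(\ell_ke_n)$ and the exterior of $B_{\ell_k}(-\ell_ke_n)$, with $\ell_k\to\infty$. For both comparison domains, $z\to4x_ny_n/|x-y|^2$. Domain monotonicity gives $G_k\to G_+$ pointwise, and (a) gives the convergence of $H_k$ in $C^1_{\rm loc}$. The value on the diagonal follows from $1-\vartheta(z)\sim c'z^{-N/2}$ as $z\to\infty$.

For (d), blow up at $x_k$. Let $y_k$ now denote the transformed pole, so that $\ell_k:=|y_k-e_n|\to\infty$. Let $d_k$ be the distance to $\R^n\setminus\Omega_k$, and put $u_k=G_k(\cdot,y_k)/G_k(e_n,y_k)$. Estimate \eqref{G} is scale invariant. Together with $d_k(z)\le d_k(y_k)+|z-y_k|$, it gives
\begin{gather*}
G_k(e_n,y_k)\asymp d_k(y_k)^s\ell_k^{-n},\\
u_k(z)\le Cd_k(z)^s\quad\text{for }|z|\le\ell_k/2,\qquad u_k(z)\le C\ell_k^n|z-y_k|^{s-n}\quad\text{for all }z .
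\end{gather*}
Consequently
\[
\int_{|z|>\ell_k/2}u_k(z)|z|^{-n-2s}\di z\le C\ell_k^{-s}\to0 .
\]
By these bounds and \eqref{poisson}, a subsequence of $u_k$ converges in $C^1_{\rm loc}(\R^n_+)$ and in $L^1((1+|z|)^{-n-2s}\di z)$. The limit $u$ is $s$-harmonic in $\R^n_+$ and satisfies $0\le u\le C(z_n)_+^s$ and $u(e_n)=1$.

By the Liouville theorem in \cite{RS}, an $s$-harmonic function in $\R^n_+$ that vanishes outside $\R^n_+$ and grows at most like $|z|^{\sigma}$ for some $\sigma<2s$ is a multiple of $(z_n)_+^s$. Hence $u=(z_n)_+^s$ and $\partial_nu_k(e_n)\to s$, which is (d).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} A. Bahri and J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988), 253--294.

\bibitem{BLR} A. Bahri, Y.Y. Li and O. Rey, \emph{On a variational problem with lack of compactness: the topological effect of the critical points at infinity}, Calc. Var. Partial Differential Equations 3 (1995), 67--93.

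\bibitem{BGR} R. M. Blumenthal, R. K. Getoor and D. B. Ray, \emph{On the distribution of first hits for the symmetric stable processes}, Trans. Amer. Math. Soc. 99 (1961), 540--554.

\bibitem{Br} G. E. Bredon, \emph{Sheaf Theory}, 2nd ed., Springer, 1997.

\bibitem{CS} Z.-Q. Chen and R. Song, \emph{Estimates on Green functions and Poisson kernels for symmetric stable processes}, Math. Ann. 312 (1998), 465--501.

\bibitem{CKL} W. Choi, S. Kim and K.-A. Lee, \emph{Asymptotic behavior of solutions for nonlinear elliptic problems with the fractional Laplacian}, J. Funct. Anal. 266 (2014), 6531--6598.

\bibitem{Da} E. B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge University Press, 1989.

\bibitem{DdPS} J. D\'avila, M. del Pino and Y. Sire, \emph{Nondegeneracy of the bubble in the critical case for nonlocal equations}, Proc. Amer. Math. Soc. 141 (2013), 3865--3870.

\bibitem{DLS} J. D\'avila, L. L\'opez R\'ios and Y. Sire, \emph{Bubbling solutions for nonlocal elliptic problems}, Rev. Mat. Iberoam. 33 (2017), 509--546; arXiv:1410.5461.

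\bibitem{dPFM1} M. del Pino, P. Felmer and M. Musso, \emph{Multi-peak solutions for super-critical elliptic problems in domains with small holes}, J. Differential Equations 182 (2002), 511--540.

\bibitem{dPFM2} M. del Pino, P. Felmer and M. Musso, \emph{Two-bubble solutions in the super-critical Bahri--Coron's problem}, Calc. Var. Partial Differential Equations 16 (2003), 113--145.

\bibitem{dPFM3} M. del Pino, P. Felmer and M. Musso, \emph{Multi-bubble solutions for slightly super-critical elliptic problems in domains with symmetries}, Bull. London Math. Soc. 35 (2003), 513--521.

\bibitem{EH} M. Eastwood and S. Huggett, \emph{Euler characteristics and chromatic polynomials}, European J. Combin. 28 (2007), 1553--1560.

\bibitem{KR} S. Khenissy and O. Rey, \emph{A criterion for existence of solutions to the supercritical Bahri--Coron's problem}, Houston J. Math. 30 (2004), 587--613.

\bibitem{Ku} T. Kulczycki, \emph{Properties of Green function of symmetric stable processes}, Probab. Math. Statist. 17 (1997), 339--364.

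\bibitem{Li} Y.Y. Li, \emph{On a singularly perturbed elliptic equation}, Adv. Differential Equations 2 (1997), 955--980.

\bibitem{MP1} R. Molle and D. Passaseo, \emph{Positive solutions of slightly supercritical elliptic equations in symmetric domains}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004), 639--656.

\bibitem{MP2} R. Molle and D. Passaseo, \emph{Multiple solutions of supercritical elliptic problems in perturbed domains}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23 (2006), 389--405.

\bibitem{Pa} D. Passaseo, \emph{Nonexistence results for elliptic problems with supercritical nonlinearity in nontrivial domains}, J. Funct. Anal. 114 (1993), 97--105.

\bibitem{PWY} S. Peng, C. Wang and S. Yan, \emph{Construction of solutions via local Pohozaev identities}, J. Funct. Anal. 274 (2018), 2606--2633.

\bibitem{PR} A. Pistoia and O. Rey, \emph{Multiplicity of solutions to the supercritical Bahri--Coron's problem in pierced domains}, Adv. Differential Equations 11 (2006), 647--666.

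\bibitem{RS} X. Ros-Oton and J. Serra, \emph{Regularity theory for general stable operators}, J. Differential Equations 260 (2016), 8675--8715.

\bibitem{So} R. Song, \emph{Sharp bounds on the density, Green function and jumping function of subordinate killed BM}, Probab. Theory Related Fields 128 (2004), 606--628.

\bibitem{SV} R. Song and Z. Vondra\v{c}ek, \emph{Potential theory of subordinate killed Brownian motion in a domain}, Probab. Theory Related Fields 125 (2003), 578--592.

\bibitem{St} R. P. Stanley, \emph{Balanced Cohen--Macaulay complexes}, Trans. Amer. Math. Soc. 249 (1979), 139--157.

\bibitem{Zh} Z. Zhao, \emph{Green function for Schr\"odinger operator and conditioned Feynman--Kac gauge}, J. Math. Anal. Appl. 116 (1986), 309--334.

\end{thebibliography}

\end{document}
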